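# The heat equation in the Tits cone and the homology of Hecke algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the Hochschild and cyclic homology of the Hecke algebra of an arbitrary Coxeter group in terms of finite Hecke algebras, over any commutative ring and for any parameters. In degree zero this proves the cocenter conjecture: elements of minimal length in the conjugacy classes give a basis of the cocenter, for all Coxeter groups, all invertible parameters and all diagram twists. In characteristic zero, when the finite parabolic subalgebras are semisimple, the higher homology agrees with that of the group algebra. We also compute periodic cyclic homology for all complex parameters, including roots of unity. The proofs rest on Sturm's theorem for the heat equation, applied to loops in the Tits cone.

## 1. Introduction

Let $(W,S)$ be a Coxeter system with $S$ finite. Let $\Omega$ be a group acting on $W$ by automorphisms that preserve $S$. Put $G=W\rtimes\Omega$, with length $\ell(v\omega)=\ell(v)$. The main case is $G=W$; the group $\Omega$ lets us include extended affine Weyl groups and twisted conjugacy classes.

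Let $R$ be a commutative ring, and let $a_s,b_s\in R$ depend only on the $G$-conjugacy class of $s\in S$. The Hecke algebra $\mathcal H$ has $R$-basis $(T_g)_{g\in G}$ and relations
$$T_gT_h=T_{gh}\quad\text{if }\ell(gh)=\ell(g)+\ell(h),\qquad T_s^2=a_sT_s+b_s .$$
The usual choice is $(a_s,b_s)=(q_s-1,q_s)$. A subset $I\subseteq S$ is *spherical* if $W_I=\langle I\rangle$ is finite, and $\mathcal H_I$ is the span of the $T_v$ with $v\in W_I$. An element $x\in G$ is *straight* if $\ell(x^n)=n\ell(x)$ for all $n\ge1$. A conjugacy class is straight if it contains such an element.

Write $C_k(\mathcal H)=\mathcal H^{\otimes(k+1)}$ for the standard cyclic module. It defines the Hochschild, cyclic and periodic cyclic homology $HH_*$, $HC_*$, $HP_*$ over $R$ [Lo]. In particular $HH_0(\mathcal H)=\mathcal H/[\mathcal H,\mathcal H]$ is the *cocenter*, whose dual is the module of traces.

### Previous results

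Geck and Pfeiffer [GP1] studied minimal length elements in conjugacy classes in order to describe traces on Hecke algebras. Marquis [Ma1] extended their reduction theorem to all Coxeter groups. For invertible $b_s$, his theorem gives a spanning set of the cocenter indexed by the conjugacy classes of $W$. That it is a basis is a folklore conjecture (see [Ch], [NPRS]). This was known for:

- finite Coxeter groups [GP1], [GKP], [HN1];
- affine Weyl groups [HN2], [CH];
- right-angled Coxeter groups [NPRS];
- Weyl groups of split Kac–Moody groups, that is, all $m_{st}\in\{2,3,4,6,\infty\}$, with a single parameter $q$.

The last case is a recent theorem of He and Schremmer [HS]. Their proof uses orbital integrals on Kac–Moody groups over finite fields, Lusztig's Fourier matrices and computer calculations.

Higher homology was computed for group algebras by Burghelea [Bu]. For complex affine Hecke algebras, away from roots of unity, $HP_*$ was computed by Baum and Nistor [BN], and $HH_*$ and $HC_*$ by Solleveld [So]. These proofs use the representation theory of affine Hecke algebras, which has no known counterpart for general $W$. Decompositions indexed by straight classes, called Newton decompositions, were obtained by He for cocenters of $p$-adic groups [He] and by Li, Nadler and Yun for affine Hecke categories [LNY].

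### New results

The following theorems hold for every $(W,S)$.

**Theorem A.** *Suppose that all $b_s$ are invertible. For each conjugacy class $\mathcal O$ of $G$, the elements $T_w$ with $w$ of minimal length in $\mathcal O$ have the same image $T_{\mathcal O}$ in $\mathcal H/[\mathcal H,\mathcal H]$. The $T_{\mathcal O}$ form an $R$-basis of the cocenter.*

Thus class polynomials are well defined, and the values of a trace on the $T_{\mathcal O}$ may be prescribed freely. Non-crystallographic groups, unequal parameters and twists are all allowed.

**Theorem B.** *Suppose that $R$ is a field of characteristic zero, all $b_s$ are nonzero, and $\mathcal H_I$ is semisimple for every spherical $I$. Then $HH_*$, $HC_*$ and $HP_*$ of $\mathcal H$ are isomorphic to those of the group algebra $RG$. In particular,*
$$HH_n(\mathcal H)\cong\bigoplus_{[w]}H_n(Z_G(w),R),$$
*where the sum is over conjugacy classes and $Z_G(w)$ is the centralizer.*

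The hypothesis holds for generic parameters and for all positive real $q_s$. The next theorem needs no such hypothesis.

**Theorem C.** *Let $G=W$ and $R=\mathbb C$, with arbitrary parameters. For spherical $I$, let $\mathcal R(I)$ be the complexified Grothendieck group of finite-dimensional $\mathcal H_I$-modules. Form the complex*
$$K_p=\bigoplus_{I_0\subsetneq\dots\subsetneq I_p\ \mathrm{spherical}}\mathcal R(I_0)^*,$$
*whose differential is the alternating sum of the deletions of $I_j$, using the transpose of restriction for $j=0$. Then*
$$HP_n(\mathcal H)\cong\bigoplus_{p\equiv n\ (\mathrm{mod}\ 2)}H_p(K_\bullet).$$
*Moreover, the Hattori–Stallings rank of every finitely generated projective $\mathcal H$-module lies in the image of $\sum_{I\ \mathrm{spherical}}\mathcal H_I$ in the cocenter.*

The last assertion is the analogue for Hecke algebras of the Bass conjecture and of the abstract Selberg principle [BB].

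All three theorems come from one structural result. A tensor $T_{u_0}\otimes\dots\otimes T_{u_k}$ determines a bi-infinite gallery, obtained by repeating reduced expressions of $u_0,\dots,u_k$ periodically. Call the tensor **taut** if the reflections in the walls that this gallery crosses more than once generate a finite group.

**Theorem D.** *For any $R$ and any parameters, the following hold.*

1. *The taut tensors span a cyclic submodule $C^{\mathrm t}\subseteq C(\mathcal H)$. The inclusion induces isomorphisms on $HH_*$, $HC_*$ and $HP_*$.*
2. *There is a decomposition of cyclic modules $C^{\mathrm t}=\bigoplus_\nu C^\nu$, indexed by the straight conjugacy classes $\nu$ of $G$.*
3. *If $G=W$, each $C^\nu$ has finite rank in each degree, and $C^{\{1\}}=\sum_{I\ \mathrm{spherical}}C(\mathcal H_I)$.*

Theorem 5.2 then expresses $C(\mathcal H)$, up to quasi-isomorphism, through twisted Hochschild complexes of the finite algebras $\mathcal H_I$.

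### Method

We view a tensor as a loop in the Tits cone modulo $G$ and evolve it by the linear heat equation. By Sturm's theorem, no wall is crossed more often than before. After a long time the loop is taut. Multiplication of the factors of a taut tensor is then controlled by a finite Hecke algebra.

The idea of shortening elements by a flow is due to He and Nie [HN1], and was developed in [Ma1] and [LNY]. The distinction between periodic and non-periodic walls is Krammer's [Kr], and our cells are related to the transversal complexes of [Ma2]. From the theory of minimal length elements we use only the case of finite Coxeter groups.

A *quasi-isomorphism* of cyclic modules, or of nonnegatively graded complexes of them, means a map inducing an isomorphism on Hochschild homology. It then also induces isomorphisms on $HC_*$ and $HP_*$ [Lo, §§2.5, 5.1].

## 2. Loops and walls

### 2.1. The Tits cone

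We recall standard facts; see [AB, §2.6] and [Kr]. Let $V$ be the geometric representation of $W$, with simple roots $\alpha_s$. The group $\Omega$ permutes these, so $G$ acts on $V$ and $V^*$. We regard roots as functions on $V^*$. Define $\rho\in V^*$ by $\alpha_s(\rho)=1$ for all $s$.

The interior $U$ of the Tits cone is open, convex and $G$-stable, and contains $\rho$. The *walls* $U\cap\ker\alpha$ are locally finite in $U$. The components of their complement, the *chambers*, are permuted simply transitively by $W$. Exactly $\ell(g^{-1}h)$ walls separate $g\rho$ from $h\rho$. The stabilizer in $W$ of a point of $U$ is generated by the reflections in the walls through that point, and is conjugate to a spherical $W_I$.

For every root $\alpha$ and every $g\in G$,
$$|\alpha(g\rho)|\ge1. \tag{2.1}$$
Indeed, write $g^{-1}\alpha=\pm\sum c_s\alpha_s$ with $c_s\geq 0$. Roots have norm $1$, and distinct simple roots have nonpositive inner product. Hence $1\le\sum c_s^2\le(\sum c_s)^2$.

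Let $P\subseteq W$ be a finite subgroup generated by reflections. The walls of its reflections, the *$P$-walls*, cut $U$ into *$P$-chambers*, which $P$ permutes simply transitively. The reflections in the walls bounding a $P$-chamber $D$ form a Coxeter generating set $S_D$ of $P$. Let $\mathcal H_D$ be the Hecke algebra of $(P,S_D)$, where each reflection has the parameters of the elements of $S$ conjugate to it. If $P$ is conjugate to $W_I$, then $\mathcal H_D\cong\mathcal H_I$.

### 2.2. Loops

A *$k$-loop* is a tuple $\sigma=(w;g_0,\dots,g_k)$ of elements of $G$, and $w$ is its *monodromy*. We extend the sequence to all $i\in\mathbb Z$ by $g_{i+k+1}=wg_i$. The group $G$ acts freely on loops by $h\sigma=(hwh^{-1};hg_0,\dots,hg_k)$. The formula
$$[\sigma]=T_{g_{-1}^{-1}g_0}\otimes T_{g_0^{-1}g_1}\otimes\dots\otimes T_{g_{k-1}^{-1}g_k}$$
identifies the $G$-orbits of $k$-loops with the standard basis of $C_k(\mathcal H)$. Degeneracies repeat an entry $g_i$, and the unsigned cyclic operator is
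$$\mathsf t\sigma=(w;g_{-1},\dots,g_{k-1}).$$

We say that $\sigma$ *crosses* a wall at step $i\in\mathbb Z$ if the wall separates $g_{i-1}\rho$ from $g_i\rho$. Let $P_\sigma$ be generated by the reflections in the walls crossed more than once. Then $\sigma$ is *taut* if $P_\sigma$ is finite. This agrees with the definition in the introduction.

For a $w$-stable set $\mathcal A$ of walls, let $\ell_{\mathcal A}(\sigma)$ be the total number of crossings of walls in $\mathcal A$ at the steps $0,\dots,k$. We write $\ell(\sigma)$ when $\mathcal A$ is the set of all walls, and $\ell_P(\sigma)$ when it is the set of $P$-walls. Deleting an entry $g_i$ does not increase $\ell_{\mathcal A}$ and preserves tautness.

### 2.3. Periodic walls

Fix $w\in G$. A wall $M$ is *periodic* if its $\langle w\rangle$-orbit $\mathcal A$ is finite. In that case $\ell_{\mathcal A}(\sigma)$ counts the crossings of $M$ in $|\mathcal A|$ consecutive periods of $\sigma$. If $M$ is not periodic, $\ell_{\mathcal A}(\sigma)$ counts all crossings of $M$, so there are finitely many.

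Let $\alpha$ be a root of a non-periodic wall $M$. The walls $w^{-n}M$ are distinct, and only finitely many walls separate two given points. Hence the sign of $\alpha(w^ng\rho)$ is constant for $n\ll0$ and for $n\gg0$, and these two signs do not depend on $g$. Let $\Psi(w)$ be the set of such roots for which the first sign is negative and the second positive. Clearly $\Psi(w)\cap-\Psi(w)=\varnothing$.

A loop with monodromy $w$ crosses a non-periodic wall an odd number of times exactly when it is the wall of a root in $\Psi(w)$. So the number $\kappa(w)$ of $\langle w\rangle$-orbits in $\Psi(w)$ is finite. For $N\ge1$ we have $\Psi(w^N)=\Psi(w)$ and $\kappa(w^N)=N\kappa(w)$.

**Lemma 2.1.** *Let $\sigma$ be taut, with monodromy $w$. The walls that it crosses more than once are exactly the periodic walls that it crosses. The non-periodic walls that it crosses are those of the roots in $\Psi(w)$, each crossed once, from the negative to the positive side. There are $\kappa(w)$ such crossings per period.*

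*Proof.* The walls crossed more than once form a finite $w$-stable set, so they are periodic. A periodic wall that is crossed at all is crossed infinitely often. The rest follows from the parity statement above. ∎

## 3. The heat flow

Fix $w\in G$. The loops with monodromy $w$ form a simplicial set $E$, whose faces delete entries and whose degeneracies repeat them. Its simplices are all tuples of elements of $G$, so $E$ is contractible. For a simplicial subset $X\subseteq E$, let $X^{\mathrm t}$ be the simplicial subset of its taut loops.

We use the familiar description of geometric realization by step functions (compare [Dr]). A point with barycentric coordinates $(t_0,\dots,t_k)$ in the simplex $(w;g_0,\dots,g_k)$ gives a function $c:[0,1)\to G$, with values $g_0,\dots,g_k$ on consecutive intervals of lengths $t_0,\dots,t_k$. Extend it to $\mathbb R$ by
$$c(t+1)=w\,c(t).$$
This identifies $|E|$ with the set of right-continuous step functions satisfying this equation. On a finite subcomplex, the topology is given by the metric
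$$d(c,c')=\operatorname{meas}\{t\in[0,1):c(t)\ne c'(t)\},$$
since a continuous bijection from a compact space to a metric space is a homeomorphism.

We define $\ell_{\mathcal A}(c)$ and tautness of $c$ using the simplex whose interior contains $c$. The crossings of the wall of $\alpha$ are then the sign changes of $t\mapsto\alpha(c(t)\rho)$.

Let $\varphi_\tau(t)=(4\pi\tau)^{-1/2}e^{-t^2/4\tau}$ be the heat kernel. We recall Sturm's theorem in the form we need; see [Po].

**Lemma 3.1.** *Let $f$ be a nowhere vanishing step function of at most exponential growth, and let $\tau>0$. If $f$ has $m<\infty$ sign changes, then $\varphi_\tau*f$ has at most $m$. If $f$ is periodic, the same holds for sign changes per period. In both cases the zeros of $\varphi_\tau*f$ are isolated.*

*Proof.* Up to a positive factor, $(\varphi_\tau*f)(2\tau z)$ equals $F(z)=\int\psi(u)e^{uz}\,du$, where $\psi(u)=f(u)e^{-u^2/4\tau}$. This function is analytic, and is nonzero by uniqueness of the Laplace transform. So its zeros are isolated.

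If $\psi$ has no sign change, $F$ has no real zero. If $\psi$ changes sign at $u_0$, then $e^{u_0z}(e^{-u_0z}F)'$ is the transform of $(u-u_0)\psi$, which has one sign change fewer. By Rolle's theorem and induction, $F$ has at most $m$ real zeros.

For periodic $f$, apply this argument to the restriction of $f$ to $L$ periods, extended by zero. Its convolution with $\varphi_\tau$ is as close as we wish to $\varphi_\tau*f$ on all but a bounded number of those periods. Divide the resulting inequality by $L$ and let $L\to\infty$. ∎

**Proposition 3.2.** *There are maps $c\mapsto c_\tau$ of $|E|$, for $\tau\ge0$, with $c_0=c$ and the following properties.*

(a) *$\ell_{\mathcal A}(c_\tau)\le\ell_{\mathcal A}(c)$ for every $w$-stable set $\mathcal A$ of walls.*

(b) *If a root is positive on $c(t)\rho$ for all $t$, then it is positive on $c_\tau(t)\rho$ for all $t$.*

(c) *For every finite subcomplex $K\subseteq|E|$, the map $(c,\tau)\mapsto c_\tau$ is continuous on $K\times[0,\infty)$.*

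(d) *For every such $K$ there is a $\tau$ such that $c_\tau$ is taut for all $c\in K$.*

*Proof.* Put $\gamma_0(t)=c(t)\rho$ and $\gamma_\tau=\varphi_\tau*\gamma_0$ for $\tau>0$. The integral converges because $\gamma_0$ grows at most exponentially. We have $\gamma_\tau(t+1)=w\gamma_\tau(t)$. Since $U$ is open and convex, $\gamma_\tau(t)\in U$.

For a root $\alpha$, write $f=\alpha\circ\gamma_0$ and $f_\tau=\alpha\circ\gamma_\tau=\varphi_\tau*f$. By §2.3, $f$ is periodic or has finitely many sign changes, so Lemma 3.1 applies. The walls are locally finite, so $\gamma_\tau$ meets them at only finitely many times in $[0,1]$.

An element $g\in G$ is determined by the chamber of $g\rho$ and the image of $g$ in $\Omega$. Define $c_\tau(t)$ to be the element whose chamber contains $\gamma_\tau(t+\varepsilon)$ for all small $\varepsilon>0$, and whose image in $\Omega$ is that of $c(t)$. Then $c_\tau\in|E|$.

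Property (a) follows from Lemma 3.1, applied to one wall in each $\langle w\rangle$-orbit. Property (b) holds because $\varphi_\tau>0$.

*Proof of (c).* Fix $\tau_1>0$. We claim that the points $\gamma_\tau(t)$, for $c\in K$, $\tau\le\tau_1$ and $t\in[0,1]$, lie in a compact subset of $U$. For small $\tau$ they are uniformly close to the convex hull of the finite set $\{c(u)\rho:c\in K,\ -1\le u\le2\}$. For the remaining $\tau$, the claim follows from joint continuity in $(c,\tau,t)$.

So the functions $c_\tau|_{[0,1)}$ take values in one finite set. By (a), they have boundedly many jumps. They therefore lie in one finite subcomplex, and it suffices to prove continuity for the metric $d$.

Let $(c^n,\tau_n)\to(c,\tau)$. Passing to a subsequence, we may assume that the $c^n$ lie in one closed simplex and that their barycentric coordinates converge. For all but finitely many $t\in[0,1)$, we then have $c^n(t)=c(t)$ eventually, and $\gamma^n_{\tau_n}(t)$ converges to $\gamma_\tau(t)$, which lies in an open chamber. For these $t$ we have $c^n_{\tau_n}(t)=c_\tau(t)$ eventually. Dominated convergence gives $d(c^n_{\tau_n},c_\tau)\to0$.

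*Proof of (d).* The loops in $K$ cross only finitely many $\langle w\rangle$-orbits of walls. By (a), the $c_\tau$ cross no others. We treat these orbits in turn.

Let $\alpha$ be a root of a non-periodic wall. There is an $L\ge1$ such that, for every $c\in K$, the function $f$ has constant sign on $(-\infty,-L)$ and on $(L,\infty)$. Also, $f$ is bounded on $[-L,L]$ uniformly in $c$.

Suppose the two signs agree, say both are positive. By (2.1), $f\ge1-A\mathbf 1_{[-L,L]}$ for a constant $A$ independent of $c$. Hence
$$f_\tau\ge1-2AL(4\pi\tau)^{-1/2}>0$$
for large $\tau$, and the wall is not crossed.

Suppose the two signs differ. The same estimate applies to $\tilde f(u)=uf(u)$, so $\varphi_\tau*\tilde f$ has no zero for large $\tau$. Now
$$\frac{d}{dt}\Big(e^{t^2/4\tau}f_\tau(t)\Big)=\frac{e^{t^2/4\tau}}{2\tau}\,(\varphi_\tau*\tilde f)(t).$$
So $f_\tau$ has at most one zero. Thus for all large $\tau$, uniformly in $c\in K$, every non-periodic wall is crossed at most once.

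Let $\Delta$ be the finite set of roots of the periodic walls crossed by loops in $K$. Choose $N\geq1$ such that $w^N$ fixes $\Delta$ pointwise, and put
$$z(c)=\frac1N\int_0^N c(t)\rho\,dt\in U.$$
For $\alpha\in\Delta$ the function $f$ has period $N$. So $f_\tau$ tends to its mean $\alpha(z(c))$ as $\tau\to\infty$, uniformly in $t$ and $c\in K$.

The set $Z=z(K)$ is compact, and $\Delta$ has finitely many subsets. Hence there is an $\varepsilon>0$ such that, whenever $\Delta'\subseteq\Delta$ has no common zero in $Z$, we have $\max_{\alpha\in\Delta'}|\alpha|\ge\varepsilon$ on $Z$. For large $\tau$, the roots of the periodic walls crossed by $c_\tau$ all satisfy $|\alpha(z(c))|<\varepsilon$. These walls therefore have a common point in $U$, and their reflections generate a finite group. ∎

**Corollary 3.3.** *Let $\mathcal A$ be a $w$-stable set of walls and let $n\in\mathbb Z\cup\{\infty\}$. Let $Y\subseteq U$ be a $w$-stable set defined by a family, possibly empty, of root inequalities $\alpha>0$. Let $X\subseteq E$ consist of the loops with $\ell_{\mathcal A}\le n$ and all $g_i\rho\in Y$. Then $|X^{\mathrm t}|\to|X|$ is a homotopy equivalence.*

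*Proof.* By (a), (b) and Lemma 2.1, the maps $c\mapsto c_\tau$ preserve $|X|$ and $|X^{\mathrm t}|$. A map from a disc of any dimension to $|X|$, with boundary in $|X^{\mathrm t}|$, has image in a finite subcomplex. By (c) and (d), it is homotopic as a map of pairs to a map into $|X^{\mathrm t}|$. Apply Whitehead's theorem. ∎

## 4. Cells, folding, and the proof of Theorem D

### 4.1. Cells

Let $P$ be a finite reflection subgroup normalized by $w\in G$, and put $\xi=Pw$. All elements of $\xi$ have a common power. Indeed, if $w^{N_0}$ centralizes $P$ and $N=N_0|P|$, then $(pw)^N=w^N$ for all $p\in P$. Hence the set of periodic walls, the set $\Psi$ and the number $\kappa$ are the same for all elements of $\xi$. The two sets are stable under $\xi$, and so under $P=\xi\xi^{-1}$. Every $P$-wall is periodic.

A **cell** is a pair $e=(\xi,Y)$, where $\xi$ is such a coset and $Y$ is a component of
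$$U\smallsetminus\bigcup\{\text{periodic walls that are not $P$-walls}\}$$
which is stable under $\xi$. The set $Y$ is open, convex and $P$-stable. We write $(\xi,Y)\le(\xi',Y')$ if $\xi\subseteq\xi'$ and $Y\subseteq Y'$. The group $G$ acts on the poset of cells.

A loop $(w;g_0,\dots,g_k)$ *lies in* $e$ if $w\in\xi$ and all $g_i\rho\in Y$. For a $P$-chamber $D$, let $x_D$ be the unique element of $\xi$ that stabilizes $D$.

**Lemma 4.1.** *Let $e=(\xi,Y)$ be a cell with group $P$.*

1. *Every $P$-chamber meets $Y$, and $P$ is conjugate to a spherical $W_I$.*
2. *Let $e\le e'$, with $P'$ the group of $e'$. For each $P$-chamber $D$, the set $D\cap Y$ lies in one $P'$-chamber $D'$. We have $S_D\subseteq S_{D'}$ and $x_D=x_{D'}$.*
3. *Every taut loop lies in a least cell.*
4. *For each $w\in G$, the cells whose coset contains $w$ form a nonempty connected poset. Each of them contains a taut $0$-loop with monodromy $w$.*

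*Proof.* (1) Averaging shows that the fixed set $Y^P$ is nonempty. Every $P$-chamber has $Y^P$ in its closure, so it meets the open set $Y$.

Choose $z\in Y^P$ such that every wall through $z$ contains $Y^P$. A root vanishing at $z$ then vanishes on $(V^*)^P$, so it is a linear combination of roots of $P$. It is therefore fixed by a power of $w\in\xi$. Its wall is periodic and meets $Y$, so it is a $P$-wall. Thus $P$ is the stabilizer of $z$ in $W$.

(2) The $P'$-walls are periodic, so none meets the convex set $D\cap Y$. This gives $D'\subseteq D$ with $D'\cap Y=D\cap Y$. Since $D$ and $D'$ agree near a point of $Y^P$, every wall bounding $D$ bounds $D'$. Finally, $x_D$ stabilizes $D\cap Y$, and hence $D'$.

(3) Let $\sigma=(w;g_0,\dots,g_k)$ be taut. Then $w$ normalizes $P_\sigma$. By Lemma 2.1, all $g_i\rho$ lie in one component $Y_\sigma$ of the complement of the periodic walls that are not $P_\sigma$-walls. This component is $w$-stable. Each defining generator of $P_\sigma$ fixes a point on some segment $[g_{i-1}\rho,g_i\rho]\subseteq Y_\sigma$, so it stabilizes $Y_\sigma$ too. Thus $(P_\sigma w,Y_\sigma)$ is a cell in which $\sigma$ lies.

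If $\sigma$ lies in $e$, every periodic wall that it crosses is a $P$-wall. Hence $P_\sigma\subseteq P$ and $Y_\sigma\subseteq Y$.

(4) The last assertion follows from Corollary 3.3 with $n=\infty$. That corollary also shows that $E^{\mathrm t}$ is nonempty and connected. By (3), each taut edge lies in a cell, and two cells containing the same taut vertex have a common lower bound. ∎

Let $\nu(e)$ be the conjugacy class of $x_D$. It does not depend on $D$. The pair $(\{x_D\},Y\cap D)$ is a cell with trivial group, so it contains a taut loop $(x_D;g)$ that crosses no wall twice. This says that $g^{-1}x_Dg$ is straight, of length $\kappa(x_D)$. So $\nu(e)$ is a straight class.

By (2) and (4), $\nu(e)$ is the same for all cells whose coset contains a given $w$. Denote it by $\nu(w)$. If $w$ is straight, then $(w;1)$ is taut with $P_\sigma=1$, so $\nu(w)$ is the class of $w$.

### 4.2. Folding

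Fix a cell $e=(\xi,Y)$, with group $P$ and root set $\Psi$. For $g,h\in G$, write $g\preceq h$ if every root $\alpha$ with $\alpha(g\rho)<0<\alpha(h\rho)$ is a root of $P$ or belongs to $\Psi$. This relation is transitive, and is invariant under left multiplication by $\xi$ and $P$. By Lemma 2.1 and the equality $\Psi\cap-\Psi=\varnothing$,
$$\text{a loop in $e$ is taut}\iff g_{i-1}\preceq g_i\ \text{ for all }i. \tag{4.1}$$

Choose a $P$-chamber $D$, and define $p(g)\in P$ by $g\rho\in p(g)D$. Put
$$T(g,h)=T_{g^{-1}h}\in\mathcal H,\qquad T_D(g,h)=T_{p(g)^{-1}p(h)}\in\mathcal H_D .$$
Define $m_r=m_r(g,g',g'')\in R$, for $r\in P$, by
$$T_D(g,g')\,T_D(g',g'')=\sum_{r\in P}m_r\,T_D(g,rg''). \tag{4.2}$$
These coefficients do not depend on $D$, because conjugation by $u\in P$ identifies $\mathcal H_D$ with $\mathcal H_{uD}$.

**Lemma 4.2.** *If $g\preceq g'\preceq g''$, then in $\mathcal H$ we have*
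$$T(g,g')\,T(g',g'')=\sum_{r\in P}m_r\,T(g,rg''),$$
*and $g\preceq rg''$ whenever $m_r\ne0$.*

*Proof.* We use induction on $\ell(g'^{-1}g'')$. The case of length zero is clear. Otherwise write $g''=hs$, with $s\in S$ and $\ell(g'^{-1}h)<\ell(g'^{-1}g'')$. Then $g'\preceq h\preceq hs$ and $T(g',g'')=T(g',h)T_s$.

By induction, $T(g,g')T(g',h)$ is a combination of terms $T(g,rh)$ with $g\preceq rh$, with the same coefficients as in $\mathcal H_D$. We multiply each term by $T_s$. Let $M$ be the wall between $h\rho$ and $hs\rho$.

Suppose that $M$ is not a $P$-wall. Its root $\alpha$ with $\alpha(h\rho)<0$ lies in $\Psi$, and hence so does $r\alpha$. If $rM$ separated $g\rho$ from $rh\rho$, the relation $g\preceq rh$ would give $-r\alpha\in\Psi$, which is impossible. So $T(g,rh)T_s=T(g,rhs)$. Since $p(hs)=p(h)$, the coefficients in (4.2) are also unchanged.

Suppose that $M$ is a $P$-wall. Then $h\in Pg''$, and $p(hs)=p(h)s'$ for some $s'\in S_D$ conjugate to $s$. Since $M$ does not separate $g'\rho$ from $h\rho$, we have $T_D(g',g'')=T_D(g',h)T_{s'}$. Now
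$$T(g,rh)\,T_s=\begin{cases}a_s\,T(g,rh)+b_s\,T(g,rhs)&\text{if $rM$ separates $g\rho$ from $rh\rho$},\\ T(g,rhs)&\text{otherwise.}\end{cases}$$
The same formula, with the same two cases, holds for $T_D(g,rh)T_{s'}$. So the coefficients again agree.

In both cases $g\preceq rh\preceq rhs$, which proves the last assertion. ∎

For a $k$-loop $\sigma$ in $e$ with $k\geq1$, for $0\le i\le k$, and for $r\in P$, put
$$\partial_i^r\sigma=(rw;\,g_0,\dots,g_{i-1},\,rg_{i+1},\dots,rg_k).$$
This is again a loop in $e$. If $\sigma$ is taut, Lemma 4.2 gives the Hochschild face maps:
$$d_i[\sigma]=\sum_{r\in P}m_r(g_{i-1},g_i,g_{i+1})\,[\partial_i^r\sigma]. \tag{4.3}$$
By (4.1), every loop occurring here with nonzero coefficient is taut.

### 4.3. Proof of Theorem D

Every taut loop lies in a cell. Its degeneracies, its cyclic shift and the terms of its faces (4.3) are taut loops in the same cell. So $C^{\mathrm t}$ is a cyclic submodule. It is the direct sum of the cyclic submodules $C^\nu$ spanned by the taut loops whose monodromy satisfies $\nu(w)=\nu$. This proves (2).

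Filter $C(\mathcal H)$ and $C^{\mathrm t}$ by $\ell(\sigma)$. The product $T_uT_v$ equals $T_{uv}$ when lengths add. Otherwise it involves only elements of length less than $\ell(u)+\ell(v)$. Let $E_n(w)$ be the simplicial set of loops with monodromy $w$ and length at most $n$. The $n$-th graded piece of the Hochschild complex is then
$$\Big(\bigoplus_{w\in G}C_*\big(E_n(w),E_{n-1}(w);R\big)\Big)_G ,$$
where $C_*$ denotes unnormalized simplicial chains and the subscript denotes coinvariants. The graded piece of $C^{\mathrm t}$ is given by the same formula with taut loops.

Before we take coinvariants, the inclusion is a quasi-isomorphism by Corollary 3.3. Both sides are nonnegatively graded complexes of free $RG$-modules. So the inclusion is a chain homotopy equivalence over $RG$, and it remains a quasi-isomorphism on coinvariants. The filtration is exhaustive and starts at $0$. This proves (1).

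Let $G=W$. The number $\kappa$ is constant on $C^\nu$, equal to the length of a straight element of $\nu$. By Lemmas 2.1 and 4.1, each factor of a basis tensor of $C^\nu$ has length at most $\kappa+\max_I|W_I|$, with $I$ spherical. So $C^\nu$ has finite rank in each degree.

We have $\nu=\{1\}$ exactly when $\kappa=0$, that is, when the taut loop crosses only periodic walls. Normalize such a loop by $g_{-1}=1$, and concatenate reduced expressions of its factors into a word $s_1\cdots s_m$. The reflections $s_1\cdots s_j\cdots s_1$ all lie in $P_\sigma$, and so do all the $s_j$, by induction. Thus the factors lie in one finite $W_I$. Conversely, a loop whose factors lie in a finite $W_I$ is taut and has monodromy of finite order, so $\kappa=0$. This proves (3). ∎

## 5. Reduction to finite Hecke algebras

For a cell $e=(\xi,Y)$ with group $P$, let $B^e_k$ be the free $R$-module on the $P$-orbits $\langle\sigma\rangle$ of *all* $k$-loops in $e$. Define degeneracies by repetition, and faces by the right side of (4.3) with $\langle\cdot\rangle$ in place of $[\cdot]$.

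This is a simplicial module, as the following description shows. Choose a $P$-chamber $D$, and put $x=x_D$ and $J=\{y\in G:y\rho\in Y\cap D\}$. Conjugation by $x$ preserves $S_D$. Let $\mathcal H_Dx$ be the corresponding twisted bimodule. It has basis $T_{px}=T_px$ for $p\in P$, with $xT_p=T_{xpx^{-1}}x$.

Write $g_i=p_iy_i$ with $p_i\in P$ and $y_i\in J$. The assignment
$$\langle w;g_0,\dots,g_k\rangle\longmapsto\big(T_{p_k^{-1}wp_0}\otimes T_{p_0^{-1}p_1}\otimes\dots\otimes T_{p_{k-1}^{-1}p_k}\big)\otimes(y_0,\dots,y_k)$$
is a bijection of bases. By (4.2) it respects faces, and it clearly respects degeneracies. Thus
$$B^e_\bullet\cong C_\bullet(\mathcal H_D,\mathcal H_Dx)\otimes R[J^{\bullet+1}], \tag{5.1}$$
where the first factor is the Hochschild simplicial module and the tensor product is degreewise. The simplicial set $J^{\bullet+1}$ is contractible, so the Eilenberg–Zilber theorem gives
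$$H_*(B^e)\cong HH_*(\mathcal H_D,\mathcal H_Dx). \tag{5.2}$$

For $e\le e'$, the map $\langle\sigma\rangle\mapsto\langle\sigma\rangle$ from $B^e$ to $B^{e'}$ is simplicial. Indeed, by Lemma 4.1(2), it corresponds under (5.1) to the parabolic inclusion $\mathcal H_D\subseteq\mathcal H_{D'}$ and the inclusion $J\subseteq J'$. Each $h\in G$ induces an isomorphism $B^e\to B^{he}$, compatible with these maps.

The taut loops span a simplicial submodule $B^{e,\mathrm t}\subseteq B^e$. By (4.3), $\langle\sigma\rangle\mapsto[\sigma]$ is a simplicial map $B^{e,\mathrm t}\to C^{\mathrm t}$.

**Lemma 5.1.** *The inclusion $B^{e,\mathrm t}\to B^e$ is a quasi-isomorphism.*

*Proof.* Filter by $\ell_P$. Let $X_n(w)$ be the simplicial set of loops in $e$ with monodromy $w$ and $\ell_P\le n$. The $n$-th graded piece of $B^e$ is
$$\Big(\bigoplus_{w\in\xi}C_*\big(X_n(w),X_{n-1}(w);R\big)\Big)_P,$$
and similarly for taut loops. Corollary 3.3 applies to $X_n(w)$, and $P$ acts freely on loops. Conclude as in §4.3. ∎

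Now form the double complex
$$\mathcal B_{p,k}=\Big(\bigoplus_{e_0<\dots<e_p}B^{e_0}_k\Big)_G .$$
Its differential in the $p$-direction is the alternating sum of the deletions of the $e_j$. Define $\mathcal B^{\mathrm t}$ in the same way from the $B^{e,\mathrm t}$.

The operator $\mathsf t$ of §2.2 acts on each $B^e$. The formula for $\partial_i^r$ gives $d_0\mathsf t=d_k$ and $d_i\mathsf t=\mathsf td_{i-1}$ for $i\ge1$, and the relations with degeneracies are immediate. On a loop with monodromy $w$, the operator $\mathsf t^{k+1}$ acts as $w^{-1}$. This element fixes the flag $e_0<\dots<e_p$, so $\mathsf t^{k+1}=1$ on coinvariants. Thus $\mathcal B$ and $\mathcal B^{\mathrm t}$ are complexes of cyclic modules.

**Theorem 5.2.** *For any $R$ and any parameters, the maps*
$$C(\mathcal H)\longleftarrow C^{\mathrm t}\longleftarrow\mathcal B^{\mathrm t}\longrightarrow\mathcal B$$
*are quasi-isomorphisms of complexes of cyclic modules.*

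*Proof.* For the first map, this is Theorem D(1).

Let $\phi=(e_0<\dots<e_p)$ be a flag, $G_\phi$ its stabilizer, and $P_0$ the group of $e_0$. Then $P_0$ is a normal subgroup of $G_\phi$. So $\mathcal B^{\mathrm t}_{p,k}$ has as a basis the $G$-orbits of pairs $(\phi,\sigma)$, with $\sigma$ a taut $k$-loop in $e_0$.

The group $G$ acts freely on loops. Hence $\mathcal B^{\mathrm t}_{\bullet,k}$ is the direct sum, over the orbits of taut $k$-loops $\sigma$, of the chain complex of the poset of cells containing $\sigma$. By Lemma 4.1(3), this poset has a least element, so it is contractible. Therefore $\mathcal B^{\mathrm t}_{\bullet,k}$ resolves $C^{\mathrm t}_k$, and the second map is a quasi-isomorphism.

Finally, $\mathcal B_{p,\bullet}$ is the direct sum, over the orbits of flags $\phi$, of the coinvariants of $G_\phi/P_0$ on $B^{e_0}$. This group acts freely on the bases of $B^{e_0}$ and $B^{e_0,\mathrm t}$. So the quasi-isomorphism of Lemma 5.1 remains one on coinvariants. This handles the third map. ∎

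## 6. Proofs of Theorems A and B

In this section all $b_s$ are invertible. We first recall the finite case.

**Lemma 6.1** ([GP1], [GKP], [HN1]). *Let $P$ be a finite Coxeter group with Hecke algebra $A$, and let $\delta$ be a diagram automorphism preserving the parameters. For each $P$-conjugacy class in $P\delta$, the $T_w$ with $w$ of minimal length have the same image in $HH_0(A,A\delta)$. These images form a basis.*

*Proof.* By [HN1, Theorem 3.1], each element of a class can be brought to minimal length by conjugations by simple reflections that never increase length. By the same theorem, two elements of minimal length in a class are joined by length-preserving steps $w\mapsto u^{-1}wu$, with $u\in P$, in which $wu$ or $u^{-1}w$ has length $\ell(w)+\ell(u)$.

The $T_u$ are invertible, so the second statement shows that the images are well defined. The first statement and the quadratic relation show, by induction on length, that they span.

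Since $HH_0$ commutes with base change, it suffices to prove independence over the universal ring $\mathbb Z[a_s,b_s^{\pm1}]$. Put $\Gamma=P\rtimes\langle\delta\rangle$, a finite group. The algebra $A\rtimes\langle\delta\rangle$ specializes to $\mathbb C\Gamma$. By Tits' deformation theorem [GP2, §7.4], its cocenter over the fraction field has dimension equal to the number of conjugacy classes of $\Gamma$. The spanning statement, applied to all powers of $\delta$, gives one generator for each such class. These generators are therefore independent. Finally, the $P$-classes in $P\delta$ are conjugacy classes of $\Gamma$. ∎

For a cell $e=(\xi,Y)$, let $\mathrm{Cl}(e)$ be the set of $P$-conjugacy classes in $\xi$. By (5.2) and Lemma 6.1, there is an isomorphism
$$R[\mathrm{Cl}(e)]\xrightarrow{\ \sim\ }H_0(B^e). \tag{6.1}$$
It sends the class of $w$ to the class of any $0$-loop $\langle w;g\rangle$ in $e$ for which $\ell_P(w;g)$ is minimal.

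**Lemma 6.2.** *The isomorphisms (6.1) are compatible with the action of $G$ and with the maps induced by $e\le e'$.*

*Proof.* The first assertion is clear. For the second, let $w\in\xi$. By Lemma 4.1(2), the $P'$-chambers meeting $Y$ are the $pD'$ with $p\in P$. They form a $w$-stable residue in the Coxeter complex of $P'$.

Projection onto this residue commutes with $w$ and does not increase gallery distance (this argument is taken from [Ma1, Lemma 7.1]). So $\ell_{P'}(w;g)$ attains its minimum at some $g$ with $g\rho\in Y$. For all $g$ with $g\rho\in Y$, it equals $\ell_P(w;g)$. Hence a minimizing loop for $e$ is also minimizing for $e'$. ∎

**Proof of Theorem A.** By Theorem 5.2 and Lemma 6.2,
$$HH_0(\mathcal H)\cong\big(\operatorname{colim}_e H_0(B^e)\big)_G\cong R\big[G\backslash\operatorname{colim}_e\mathrm{Cl}(e)\big].$$
The set on the right consists of the pairs $(w,e)$, with $w$ in the coset of $e$, modulo the action of $G$ and the relations $(w,e)\sim(w,e')$ for $e\le e'$. By Lemma 4.1(4), it is the set of conjugacy classes of $G$.

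So the cocenter is free on the conjugacy classes. The basis vector for the class of $w$ is the image of $T_{g^{-1}wg}$, for any taut loop $(w;g)$ that minimizes $\ell_P$ in some cell containing it. It remains to identify this vector.

Let $w$ have minimal length $n$ in its class. By Corollary 3.3, the vertex $(w;1)$ is joined by edges of $E_n(w)$ to a taut vertex $(w;g)$, necessarily of length $n$. Such an edge has tensor $T_u\otimes T_v$, and its ends have tensors $T_{uv}$ and $T_{vu}$. Since
$$\ell(u)+\ell(v)\le n\le\min(\ell(uv),\ell(vu)),$$
these equal $T_uT_v$ and $T_vT_u$. Hence $T_w$ and $T_{g^{-1}wg}$ have the same image in the cocenter.

Choose a cell $e$ containing $(w;g)$. By Corollary 3.3, the minimum of $\ell_P$ over the $0$-loops in $e$ with monodromy $w$ is attained at a taut loop. On taut loops, $\ell=\ell_P+\kappa(w)$ by Lemma 2.1. As $(w;g)$ minimizes $\ell$, it minimizes $\ell_P$. So the image of $T_w$ is the basis vector for its class. ∎

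**Proof of Theorem B.** For a cell $e=(\xi,Y)$, put $G_Y=\{g\in G:g\rho\in Y\}$ and
$$\overline B{}^{\,e}_k=R[\mathrm{Cl}(e)]\otimes R\big[(P\backslash G_Y)^{k+1}\big].$$
Faces and degeneracies delete and repeat cosets. The operator $\mathsf t$ fixes the first factor and sends $(Pg_0,\dots,Pg_k)$ to $(\xi^{-1}g_k,Pg_0,\dots,Pg_{k-1})$. Assemble these modules into $\overline{\mathcal B}$, just as the $B^e$ were assembled into $\mathcal B$. This complex of cyclic modules does not depend on the parameters.

Let $\epsilon:B^e_k\to H_0(B^e)=R[\mathrm{Cl}(e)]$ be the augmentation. In terms of (5.1), it multiplies the Hecke factors and takes the class of the product in $HH_0(\mathcal H_D,\mathcal H_Dx)$. Applying $\mathsf t$ permutes the factors of this product cyclically, so $\epsilon\mathsf t=\epsilon$. Consider the map
$$B^e\to\overline B{}^{\,e},\qquad\langle\sigma\rangle\mapsto\epsilon\langle\sigma\rangle\otimes(Pg_0,\dots,Pg_k).$$
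It is simplicial and commutes with $\mathsf t$. By Lemma 6.2, it is natural in $e$ and $G$-equivariant.

By Lemma 4.1(1), $\mathcal H_D$ is isomorphic to some $\mathcal H_I$ with $I$ spherical. It is thus semisimple over a field of characteristic zero, and hence separable. So $HH_k(\mathcal H_D,\mathcal H_Dx)=0$ for $k>0$, and (5.2) shows that our map is a quasi-isomorphism.

For a flag $\phi$ starting at $e$, the group $G_\phi/P$ acts freely on $P\backslash G_Y$. So both complexes are free over $R[G_\phi/P]$, and the map remains a quasi-isomorphism on coinvariants. Thus $\mathcal B\to\overline{\mathcal B}$ is a quasi-isomorphism.

By Theorem 5.2, $C(\mathcal H)$ is therefore quasi-isomorphic to $\overline{\mathcal B}$. The parameters $(a_s,b_s)=(0,1)$ also satisfy the hypothesis, so the same is true of $C(RG)$. The formula for $HH_n$ is now Burghelea's formula for group algebras [Bu], [Lo, §7.4]. ∎

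## 7. Proof of Theorem C

The next lemma adapts the argument of Rinehart and Goodwillie that derivations act trivially on periodic cyclic homology; see [Go] and [Lo, §4.1].

**Lemma 7.1.** *Suppose $\mathbb Q\subseteq R$. Let $\nu$ be a straight class whose straight elements have length $\kappa>0$. Then Connes' periodicity operator $\mathsf S$ vanishes on $HC_*(C^\nu)$.*

*Proof.* Let $\mathsf n_i$ be the operator on $C^\nu_k$ that multiplies $[\sigma]$ by the number of non-periodic walls crossed at step $i$. Then $\sum_{i=0}^k\mathsf n_i=\kappa$.

In each term of (4.3), the steps that are not merged keep their weights, because $P$ permutes the non-periodic walls. The total is still $\kappa$. So the weight of the merged step is the sum of the two old weights.

Use the standard operators
$$\lambda=(-1)^k\mathsf t,\qquad\mathsf N=\sum_{j=0}^k\lambda^j,\qquad\mathsf b=\sum_{i=0}^k(-1)^id_i,\qquad\mathsf b'=\sum_{i=0}^{k-1}(-1)^id_i.$$
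They satisfy $\mathsf b'\mathsf N=\mathsf N\mathsf b$ and $(1-\lambda)\mathsf N=\mathsf N(1-\lambda)=0$. For $k\geq1$, additivity of the weights gives
$$\mathsf b\,\mathsf n_0-\mathsf n_0\mathsf b'=-d_0\mathsf n_1+(-1)^kd_k\mathsf n_0=-d_0\mathsf n_1(1-\lambda).$$
Hence $\mathsf b\,\mathsf n_0\mathsf N=\mathsf n_0\mathsf N\mathsf b$. So $\mathsf n_0\mathsf N$ defines a chain map from Connes' complex $C^\nu/(1-\lambda)$ to $C^\nu$. Its composite with the projection back to $C^\nu/(1-\lambda)$ is multiplication by $\sum_i\mathsf n_i=\kappa$.

Since $\mathbb Q\subseteq R$, Connes' complex computes $HC_*$ and $\kappa$ is invertible. Thus $HH_*(C^\nu)\to HC_*(C^\nu)$ is onto. Connes' exact sequence gives $\mathsf S=0$. ∎

**Proof of Theorem C.** By Theorem D, $C(\mathcal H)$ is quasi-isomorphic to $C^{\{1\}}\oplus C'$, where $C'=\bigoplus_{\nu\ne\{1\}}C^\nu$. By Lemma 7.1, $\mathsf S=0$ on $HC_*(C')$. Hence $HP_*(C')=0$, and $HP_*(\mathcal H)=HP_*(C^{\{1\}})$.

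The Chern character shows that the Hattori–Stallings rank of a finitely generated projective module lies in the image of $\mathsf S:HC_2\to HC_0$ [Lo, §8.3]. So its component in $HC_0(C')$ is zero. With Theorem D(3), this proves the last assertion.

For each basis tensor of $C^{\{1\}}$, there is a least spherical $I$ such that $\mathcal H_I$ contains all its factors. As in the proof of Theorem 5.2, it follows that
$$\bigoplus_{I_0\subsetneq\dots\subsetneq I_p\ \mathrm{spherical}}C(\mathcal H_{I_0}),\qquad 0\le p\le|S|, \tag{7.1}$$
is a finite resolution of $C^{\{1\}}$ by cyclic modules.

Regard $\mathcal R(I)^*$ as a constant cyclic module. Define
$$C(\mathcal H_I)\to\mathcal R(I)^*,\qquad h_0\otimes\dots\otimes h_k\mapsto\big(M\mapsto\operatorname{tr}(h_0\cdots h_k\mid M)\big).$$
This is a map of cyclic modules, natural in $I$. It factors through $C(\mathcal H_I/\mathrm{rad}\,\mathcal H_I)$. The first map in this factorization is an isomorphism on $HP_*$, by Goodwillie's theorem that $HP_*$ is unchanged by nilpotent ideals in characteristic zero [Go]. The second is a quasi-isomorphism, by Wedderburn's theorem and Morita invariance.

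The resolution (7.1) is finite, so its $HP_*$ is that of the complex $K_\bullet$ of constant cyclic modules. The normalized mixed complex of the latter is $K_\bullet$ with zero Connes operator. Its periodic homology is $\bigoplus_{p\equiv n\ (\mathrm{mod}\ 2)}H_p(K_\bullet)$. ∎

**Remarks.** The invertibility hypothesis in Theorem A cannot be dropped: for $W=S_3$ over $\mathbb Z[q]$, the cocenter has $q$-torsion [HS, §1.1]. The semisimplicity hypothesis in Theorem B cannot be dropped either. For $W$ of type $A_1$ and $q=-1$, the algebra $\mathcal H$ is the ring of dual numbers, which has nonzero Hochschild homology in every degree. Theorems D and 5.2 apply in both situations.

## References

[AB] P. Abramenko, K. S. Brown, *Buildings: Theory and Applications*, Graduate Texts in Math. 248, Springer, 2008.

[BB] P. Blanc, J.-L. Brylinski, Cyclic homology and the Selberg principle, *J. Funct. Anal.* 109 (1992).

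[BN] P. Baum, V. Nistor, Periodic cyclic homology of Iwahori–Hecke algebras, *K-Theory* 27 (2002).

[Bu] D. Burghelea, The cyclic homology of the group rings, *Comment. Math. Helv.* 60 (1985).

[Ch] H. Chen, Centralizers in Hecke algebras of any Coxeter group, arXiv:2508.14473.

[CH] D. Ciubotaru, X. He, Cocenters and representations of affine Hecke algebras, *J. Eur. Math. Soc.* 19 (2017).

[Dr] V. Drinfeld, On the notion of geometric realization, *Mosc. Math. J.* 4 (2004).

[GKP] M. Geck, S. Kim, G. Pfeiffer, Minimal length elements in twisted conjugacy classes of finite Coxeter groups, *J. Algebra* 229 (2000).

[Go] T. Goodwillie, Cyclic homology, derivations, and the free loopspace, *Topology* 24 (1985).

[GP1] M. Geck, G. Pfeiffer, On the irreducible characters of Hecke algebras, *Adv. Math.* 102 (1993).

[GP2] M. Geck, G. Pfeiffer, *Characters of Finite Coxeter Groups and Iwahori–Hecke Algebras*, Oxford Univ. Press, 2000.

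[He] X. He, Cocenters of $p$-adic groups, I: Newton decomposition, *Forum Math. Pi* 6 (2018).

[HN1] X. He, S. Nie, Minimal length elements of finite Coxeter groups, *Duke Math. J.* 161 (2012).

[HN2] X. He, S. Nie, Minimal length elements of extended affine Weyl groups, *Compos. Math.* 150 (2014).

[HS] X. He, F. Schremmer, Cocenter of Hecke algebras of Kac–Moody groups, arXiv:2609.12385.

[Kr] D. Krammer, The conjugacy problem for Coxeter groups, *Groups Geom. Dyn.* 3 (2009).

[LNY] P. Li, D. Nadler, Z. Yun, Functions on the commuting stack via Langlands duality, arXiv:2301.02618.

[Lo] J.-L. Loday, *Cyclic Homology*, 2nd ed., Grundlehren 301, Springer, 1998.

[Ma1] T. Marquis, Cyclically reduced elements in Coxeter groups, *Ann. Sci. Éc. Norm. Supér.* 54 (2021); arXiv:1812.02543.

[Ma2] T. Marquis, Structure of conjugacy classes in Coxeter groups, arXiv:2012.11015.

[NPRS] P. Nowak, S. Pooya, S. Raum, A. Skalski, Delocalised traces on Hecke algebras of right-angled, hyperbolic type, arXiv:2511.22164.

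[Po] G. Pólya, Qualitatives über Wärmeausgleich, *Z. Angew. Math. Mech.* 13 (1933).

[So] M. Solleveld, Hochschild homology of affine Hecke algebras, *J. Algebra* 384 (2013); corrected version, arXiv:1108.5286.
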